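\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fX}{\mathfrak X}
\newcommand{\kk}{\mathsf k}
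\newcommand{\kc}{\check{\mathsf k}}
\newcommand{\ww}{\mathsf w}
\newcommand{\tp}{\mathsf T}
\newcommand{\wt}{\widetilde}
\newcommand{\dd}{\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fock}[1]{\lVert #1\rVert_{\mathrm F}}
\newcommand{\ltwo}[1]{\lVert #1\rVert_{L^2}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{Spec}

\title{Density of states of non-Hermitian Kronecker random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:}
We prove the global law for non-Hermitian Kronecker random matrices whose normalized entries have bounded densities. With very high probability, the empirical eigenvalue distribution is close to the deterministic measure obtained from the Hermitized Dyson equation. The variance profiles, the structure matrices and the block diagonal expectation only have to be bounded. We assume no lower bound, irreducibility or regularity, and the result is uniform in all these data. The proof needs neither a polynomial bound on the smallest singular value nor the stability of the Dyson equation. It rests on an anti-concentration inequality for determinants and on Lomonosov's theorem.
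\end{abstract}

\section{Introduction}

The eigenvalues of a large matrix with centered i.i.d.\ entries fill a disc uniformly. This is the circular law \cite{Girko,Bai,TV}; see \cite{BC} for a survey. When the entries of a non-Hermitian matrix $X$ have different variances, nonzero means or correlations, there is still a prediction for the density of states. The resolvent of the Hermitization
\begin{equation}\label{eq:herm}
H^\zeta=\begin{pmatrix}0&X-\zeta\\ X^*-\bar\zeta&0\end{pmatrix},\qquad \zeta\in\C,
\end{equation}
is described by the \emph{matrix Dyson equation} \cite{HRS,AEK}. This equation suggests a value for $\log|\det(X-\zeta)|$, and the Laplacian of that value in $\zeta$ should be the density of the eigenvalues.

Alt, Erd\H os, Kr\"uger and Nemish \cite{AEKN} studied this picture for \emph{Kronecker random matrices}. These consist of $L\times L$ blocks, each of which is a linear combination of a few $N\times N$ random matrices with independent entries, their adjoints and a deterministic diagonal matrix. The class contains models of ecosystems and neural networks, as well as the linearizations of all noncommutative polynomials. Assuming only upper bounds on the data, they proved the global law in the Hermitian case. In the non-Hermitian case they confined the eigenvalues to a deterministic set, which they expected to be the support of the density of states. The density of states itself remained undetermined.

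The obstacle is the singularity of the logarithm. A single exponentially small singular value of $X-\zeta$ is invisible in the global law for $H^\zeta$, yet it changes the determinant at leading order. This has been overcome in two separate settings.

In the first setting the variances may differ, but the randomness is nondegenerate. For $L=1$, variances comparable to $1/N$ were treated in \cite{AEK18}. Profiles with zeros were treated in \cite{CHNR}, under a quantitative irreducibility condition or an a priori bound on the solution of the Dyson equation, using Cook's estimate on the smallest singular value \cite{Cook}. See \cite{AK24} for diagonal deformations, \cite{AK21} for centered correlated matrices satisfying a flatness condition, and \cite{HanBand} for band matrices.

In the second setting the block structure may be degenerate, but the entries are identically distributed. Convergence to the Brown measure was shown for quadratic polynomials in Ginibre matrices by Cook, Guionnet and Husson \cite{CGH}, and for any degree by Han \cite{Han1}. Very recently it was proved for all polynomials in GUE matrices by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ}, and, in probability, for polynomials in Wigner and i.i.d.\ matrices with bounded densities and $2+\eps$ moments by Han \cite{Han2}.

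In this paper we prove the non-Hermitian global law for all variance profiles, structure matrices and expectations admitted in \cite{AEKN}. The additional hypothesis is that the normalized entries have bounded densities and moments. The structure matrices may even change from entry to entry, and all data may depend on $N$ arbitrarily. In this generality $X$ can be reducible, or arbitrarily close to reducible, along any number of subspaces, and we have no a priori control of the Dyson equation near zero. We show directly that the small singular values contribute $o(N)$ to the logarithm of the determinant, uniformly over the whole class.

The proof has a probabilistic and a deterministic part. In Section~\ref{sec:anti} we regard the determinant as a polynomial in the entries of $\eps N$ rows and columns. We show that, up to a factor $\exp(C\eps|\log\eps|N)$, its typical size is at least its size under a large family of other distributions of these entries, including strongly correlated ones that we may design. This is false for general polynomials. It holds because the partial derivatives of a determinant span a space of small dimension. It then suffices to design $\eps N$ rows and columns that remove all small singular values of the remaining matrix. In Section~\ref{sec:tri} we bring the coefficients into triangular form, with diagonal blocks that are either small or irreducible. By Lomonosov's theorem, products of the coefficients generate every low-rank perturbation of an irreducible block, subject to at most one symmetry constraint. Section~\ref{sec:layers} realizes these products by paths through the designed rows and columns. Sections~\ref{sec:identity} and~\ref{sec:proofs} complete the proof.

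Several ingredients have earlier sources. The dimension of the space of partial derivatives is a tool from complexity theory due to Nisan and Wigderson \cite{NW}. Regularization by a small perturbation goes back to \'Sniady \cite{Sniady}. That a few additional rows and columns can remove small singular values was exploited for sparse matrices by Sah, Sahasrabudhe and Sawhney \cite{SSS}. A splitting of a scalar variance profile into triangular and well connected parts appears in \cite{Cook}.

\subsection{Notation}

We call the elements of $[N]=\{1,\dots,N\}$ \emph{vertices}, and the unordered pairs $e=\{i,j\}$, including $i=j$, \emph{edges}. The operator norm is denoted by $|\cdot|$ on $\C^{L\times L}$ and by $\norm{\cdot}$ otherwise, and $\norm{\cdot}_1$ is the trace norm. The matrix units are $E_{ij}$. For $B\in\C^{L\times L}\otimes\C^{N\times N}$ and $I,J\subset[N]$, we write $B_{IJ}$ for the corresponding submatrix and $B^\tp$ for the transpose. A family $(q_i)_{i\in[N]}$ of matrices is identified with the block diagonal matrix $q=\sum_iq_i\otimes E_{ii}$. A \emph{kernel} is a map $\kk\colon[N]^2\to\C^{L\times L}$. For a scalar matrix $Z$ indexed by vertices, we set $\kk\circ Z=\sum_{i,j}Z_{ij}\kk_{ij}\otimes E_{ij}$.

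For a square matrix $B$ with singular values $s_j(B)$ and for $\eta\ge0$, let
\[
\cL_\eta(B)=\frac12\log\det(B^*B+\eta^2),\qquad
\fd_\eta(B)=\cL_\eta(B)-\cL_0(B)=\frac12\sum_j\log\Big(1+\frac{\eta^2}{s_j(B)^2}\Big).
\]
Thus $\fd_\eta$ measures the contribution of the small singular values to $\cL_0(B)=\log|\det B|$.

An event holds \emph{with overwhelming probability} (w.o.p.) if, for each $D$, its complement has probability at most $C_DN^{-D}$. Unless stated otherwise, $C$ depends only on the model parameters introduced below.

\section{Main results}

\begin{definition}[Kronecker random matrix]\label{def:model}
Let $\xi_e=\xi_{ij}=\xi_{ji}\in\R^\ell$ be independent random vectors, indexed by the edges, with mean zero and identity covariance. Let $a_i,\alpha_{ij}^\mu\in\C^{L\times L}$ be deterministic, for $i,j\in[N]$ and $\mu\in[\ell]$. For $v\in\C^\ell$ put $\alpha_{ij}(v)=\sum_\mu v^\mu\alpha_{ij}^\mu$. For $y=(y_e)$ with $y_e\in\C^\ell$, put
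\begin{equation}\label{eq:W}
W(y)=\frac1{\sqrt N}\sum_{i,j=1}^N\alpha_{ij}(y_{ij})\otimes E_{ij},\qquad A=\sum_{i=1}^Na_i\otimes E_{ii}.
\end{equation}
We call $X=A+W$, with $W=W(\xi)$, a \emph{Kronecker random matrix}.
\end{definition}

The matrices of \cite[Definition 2.1]{AEKN} are
\begin{equation}\label{eq:AEKN}
\sum_\mu\alpha_\mu\otimes X_\mu+\sum_\nu(\beta_\nu\otimes Y_\nu+\gamma_\nu\otimes Y_\nu^*)+\sum_ia_i\otimes E_{ii},
\end{equation}
where $X_\mu=X_\mu^*$ and $Y_\nu$ have independent centered entries. They are of the above form: the vector $\xi_{ij}$ lists standardized real coordinates of the entries in positions $(i,j)$ and $(j,i)$, and the variances are absorbed in $\alpha_{ij}^\mu$.

The \emph{Hermitized Dyson equation} is the following system for $m_1,\dots,m_N\in\C^{2L\times2L}$:
\begin{equation}\label{eq:dyson}
-\frac1{m_i}=z-\begin{pmatrix}0&a_i-\zeta\\ a_i^*-\bar\zeta&0\end{pmatrix}
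+\frac1N\sum_{j,\mu}h_{ij}^\mu m_jh_{ji}^\mu,\qquad
h_{ij}^\mu=\begin{pmatrix}0&\alpha_{ij}^\mu\\(\alpha_{ji}^\mu)^*&0\end{pmatrix}.
\end{equation}
For $\operatorname{Im}z>0$ it has a unique solution with $\operatorname{Im}m_i>0$, and $\frac1{2LN}\sum_i\Tr m_i$ is the Stieltjes transform of a probability measure $\rho^\zeta$ on $\R$ \cite{HRS,AEKN}. We define the \emph{self-consistent density of states} $\sigma$ of $X$ by
\begin{equation}\label{eq:sigma}
U_\eta(\zeta)=\frac12\int\log(\tau^2+\eta^2)\,\rho^\zeta(\dd\tau),\qquad \sigma=\frac1{2\pi}\Delta U_0 .
\end{equation}
To see that $\sigma$ is a probability measure, let $\fX$ be the operator obtained from $X$ by replacing the $\xi_e^\mu$ by free standard semicircular elements. Then $\rho^\zeta$ is the symmetrized distribution of $|\fX-\zeta|$, see \cite{HRS}. Hence $\sigma$ is the Brown measure \cite{Brown} of $\fX$, and $U_0$ is its logarithmic potential.

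\begin{assumptions}\label{ass}
There are constants $\kappa$ and $(\varphi_p)_{p\in\mathbb N}$ such that the following hold.
\begin{enumerate}[(i)]
\item (Bounded coefficients) $|a_i|\le\kappa$ and $|\alpha_{ij}^\mu|\le\kappa$.
\item (Bounded moments) $\E|\xi_e|^p\le\varphi_p$ for all $p$.
\item (Bounded densities) Each $\xi_e$ has a density on $\R^\ell$ that is bounded by $\kappa$.
\end{enumerate}
\end{assumptions}

We refer to $L,\ell,\kappa$ and $(\varphi_p)$ as the \emph{model parameters}. Any of the coefficients may vanish or be arbitrarily small, so (iii) does not bound the variances from below.

\begin{theorem}[Global law for non-Hermitian Kronecker matrices]\label{thm:global}
Let $X$ satisfy Assumptions~\ref{ass}. For every continuous $f\colon\C\to\R$ and all $\gamma,D>0$,
\[
\P\bigg(\Big|\frac1{LN}\sum_{\lambda\in\spec X}f(\lambda)-\int f\,\dd\sigma\Big|\le\gamma\bigg)\ge1-\frac{C_{f,\gamma,D}}{N^D}.
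\]
The eigenvalues are counted with algebraic multiplicity. The constant depends only on $f,\gamma,D$ and the model parameters.
\end{theorem}

Theorem~\ref{thm:global} follows from a statement at a fixed spectral parameter. Let
\[
\Lambda_K=\Big\{\zeta\in\C\colon|\zeta|\le K,\ \frac1N\sum_i|\det(a_i-\zeta)|^{-1/L}\le K\Big\}.
\]
This set covers any fixed disc up to an area $O(1/K)$.

\begin{theorem}[Small singular values are negligible]\label{thm:small}
For all $K,\gamma,D>0$ there are $\eta>0$ and $N_0$, depending only on $K,\gamma,D$ and the model parameters, with the following property. If $X$ satisfies Assumptions~\ref{ass} and $\zeta\in\Lambda_K$, then $U_\eta(\zeta)-U_0(\zeta)\le\gamma$, and for $N\ge N_0$
\begin{align}
\P\big(\fd_\eta(X-\zeta)>\gamma N\big)&\le N^{-D},\label{eq:small}\\
\P\Big(\Big|\frac1{LN}\log|\det(X-\zeta)|-U_0(\zeta)\Big|>2\gamma\Big)&\le2N^{-D}.\label{eq:logdet}
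\end{align}
\end{theorem}

The adjoint and the transpose of a Kronecker matrix are Kronecker matrices built from the same vectors $\xi_e$. They may therefore occur among the arguments in the next result.

\begin{corollary}[Polynomials]\label{cor:poly}
For each $N$, let $X_1,\dots,X_d$ be Kronecker matrices that are built from the same $(\xi_e)$ and satisfy Assumptions~\ref{ass} with fixed model parameters. Let $P$ be a noncommutative polynomial. If the expected $*$-moments of $P(X_1,\dots,X_d)$ converge to those of an element $x$ of a tracial von Neumann algebra, then the empirical eigenvalue distribution of $P(X_1,\dots,X_d)$ converges almost surely to the Brown measure of $x$.
\end{corollary}

\begin{remark}
\begin{enumerate}[(i)]
\item The bound on $U_\eta-U_0$ is a statement about the Dyson equation alone. It shows that $\sigma$ can be computed to a given accuracy from \eqref{eq:dyson} at a distance from the real axis that depends only on that accuracy and the model parameters.
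\item The support of $\sigma$ lies in $\spec\fX=\{\zeta\colon0\in\supp\rho^\zeta\}$, which is the intersection of the self-consistent pseudospectra of \cite{AEKN}. Theorem~\ref{thm:global} turns the conjecture of \cite{AEKN} on the support of the density of states into the deterministic question whether this inclusion is an equality. We do not address that question. For polynomials in semicircular elements it is answered in \cite{CKMYZ}.
\item The proof uses compactness and gives no rate of convergence. It does not cover discrete entries.
\end{enumerate}
\end{remark}

\begin{example}
\begin{enumerate}[(i)]
\item For $L=1$, Theorem~\ref{thm:global} applies to every real Gaussian matrix with independent pairs $(x_{ij},x_{ji})$, variances $O(1/N)$ and bounded diagonal expectation. The correlation within each pair and the pattern of vanishing entries are arbitrary.
\item Let $A=0$, and suppose that the $L\times L$ entries $x_{ij}$ of $X$ satisfy $\E\,x_{ij}\otimes x_{ji}=0$ for $i\ne j$ and $\sum_j\E\,x_{ij}x_{ij}^*=\sum_j\E\,x_{ji}^*x_{ji}=1$ for all $i$. Then the $*$-moments of $X$ converge to those of a circular element, so $X$ obeys the circular law.
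\item Corollary~\ref{cor:poly} applies to every polynomial in independent triangular complex Gaussian matrices and their adjoints. The limits are polynomials in free DT-operators \cite{DH}.
\end{enumerate}
\end{example}

\section{Anti-concentration of determinants}\label{sec:anti}

This section uses only Assumptions~\ref{ass}~(ii) and (iii). Its constants do not depend on the sizes of $a_i$ and $\alpha_{ij}^\mu$. We start with a version of the Carbery--Wright inequality \cite{CW} for independent variables with bounded densities. It is proved in Appendix~\ref{app}.

\begin{lemma}[Small ball estimate]\label{lem:ball}
For each $d$ there are $c_d,C_d>0$ with the following property. Let $p\ne0$ be a polynomial of degree at most $d$ in any number of the $\xi_e$, with values in a finite-dimensional Hilbert space. Then $\P(|p|\le t\ltwo p)\le C_dt^{c_d}$ for all $t>0$.
\end{lemma}

For a polynomial $p(y)=\sum_\beta p_\beta y^\beta$, in multi-index notation, we define the \emph{Fock norm} by
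\[
\fock p^2=\sum_\beta\beta!\,|p_\beta|^2 .
\]
It is the $L^2$-norm of $p$ evaluated at independent standard complex Gaussians. It does not increase when some variables are set to zero. The Fock norm may be much larger than $\ltwo{p(\xi)}$, and the ratio can grow like a power of the number of variables in each degree. The polynomial $1-N^{-1}\sum_{j\le N}y_j^2$ is an example. For determinants the two norms are much closer.

\begin{lemma}[Comparison of norms]\label{lem:norms}
Let $1\le n\le N$ and $d=2Ln$. Let $p(y)$ be the determinant of a matrix of size at most $LN$ that depends affinely on $y=(y_e)$. Suppose that $p$ has total degree at most $d$, and degree at most $2L$ in each $y_e$. Then
\[
(CN/n)^{-d}\fock p\le\ltwo{p(\xi)}\le(CN/n)^d\fock p .
\]
Here $e$ may run through any finite index set.
\end{lemma}

\begin{proof}
A partial derivative of $p$ of order $j$ is a linear combination of the minors obtained by deleting $j$ rows and $j$ columns. Hence the partial derivatives of $p$ span a space of dimension at most
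\[
R=\sum_{j\le d}\binom{LN}j^2\le(\mathrm eN/n)^{2d}.
\]

\emph{Step 1.} Consider a differential operator $\cD=\prod_e\big(1+\sum_{2\le|\beta_e|\le2L}b_{e,\beta_e}\partial_e^{\beta_e}\big)$ with $|b_{e,\beta_e}|\le C$. We claim that
\begin{equation}\label{eq:D}
\fock{\cD p}^2\le C^dR\,\fock p^2 .
\end{equation}
We have $\cD p=\sum_\beta b_\beta\partial^\beta p$ with $|b_\beta|\le C^d$. The sum runs over the multi-indices with $|\beta|\le d$ and $|\beta_e|\in\{0,2,3,\dots,2L\}$ for all $e$. Since $|\beta_e|\ne1$, we can split $\beta=\beta'+\beta''$ so that $\beta$, $\beta'$ and $\beta''$ are nonzero at the same indices $e$. For a linear functional $\phi$ on polynomials, the matrix
\[
T_{\beta\delta}=b_\beta\,\phi(\partial^{\beta'}\partial^{\delta''}p)
\]
has trace $\phi(\cD p)$. Its rank is at most $R$, because its column $\delta$ is a fixed linear function of $\partial^{\delta''}p$. Thus $|\phi(\cD p)|^2\le R\sum_{\beta,\delta}|T_{\beta\delta}|^2$.

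A multi-index $\nu$ with $|\nu|\le d$ equals $\beta'+\delta''$ for at most $C^d$ pairs $(\beta,\delta)$, since both are supported in the support of $\nu$. We let $\phi$ run through the coordinates in the orthonormal basis of normalized monomials and obtain
\[
\fock{\cD p}^2\le C^dR\sum_\nu\fock{\partial^\nu p}^2 .
\]
Now $\nu!\le C^d$ whenever $\partial^\nu p\ne0$, and $\sum_\nu\fock{\partial^\nu p}^2/\nu!=\sum_\beta2^{|\beta|}\beta!|p_\beta|^2$. This proves \eqref{eq:D}. The argument used only the degree bounds and the dimension bound.

\emph{Step 2.} Let $\wt p(y)=\E\,p(y+\xi)=\prod_e\psi_e(\partial_e)p(y)$, where $\psi_e$ is the formal moment generating function of $\xi_e$. The polynomial $\wt p$ is a linear combination of derivatives of $p$, so it satisfies the same degree and dimension bounds. As $\xi_e$ is centered, neither $\psi_e$ nor $1/\psi_e$ has a linear term. By \eqref{eq:D}, the norms $\fock p$ and $\fock{\wt p}$ agree up to a factor $C^d\sqrt R$.

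Finally, $p=\sum_\beta\wt p_\beta\prod_eQ_{e,\beta_e}(y_e)$ with the Appell polynomials $Q_{e,\beta}=\psi_e(\partial_e)^{-1}y_e^\beta$. We have $Q_{e,0}=1$, and $\E\,Q_{e,\beta}(\xi_e)=0$ for $\beta\ne0$. Hence terms whose multi-indices are nonzero at different sets of indices $e$ are orthogonal in $L^2$. The Gram matrix of $(Q_{e,\beta}(\xi_e))_{1\le|\beta|\le2L}$ is bounded above by the moment assumption, and below by the density assumption. Each term has at most $d$ nontrivial factors. Therefore $\ltwo{p(\xi)}$ and $\fock{\wt p}$ agree up to a factor $C^d$.
\end{proof}

By the Cauchy--Binet formula, $\cL_\eta(B)=\log|P_\eta(B)|$. Here $P_\eta(B)$ is the vector of all minors of $B$, and a minor with $j$ deleted rows carries the weight $\eta^j$. Given $J\subset[N]$, we freeze $y_e=\xi_e$ on the edges disjoint from $J$. We write $p_{\eta,J}$ for $P_\eta(A+W(y))$, regarded as a polynomial in the remaining variables. In particular, $p_{0,J}$ is the determinant.

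\begin{proposition}[Typical size of the determinant]\label{prop:typical}
Let $0<\eps\le1$, $|J|\le\eps N$ and $\eta\ge0$. With probability at least $1-2\mathrm e^{-\eps N}$, the numbers $\cL_\eta(X)$ and $\log\fock{p_{\eta,J}}$ are both $-\infty$ or differ by at most $C\eps N\log(\mathrm e/\eps)$.
\end{proposition}

\begin{proof}
We condition on the frozen variables, and may assume $J\neq\emptyset$ and $p=p_{\eta,J}\ne0$. Group the edges meeting $J$ according to their smallest vertex in $J$. The variables of one group occupy $L$ rows and $L$ columns, so $p$ has degree at most $2L$ in each group.

Let $\nu_j$ be the $L^2$-norm of $p(\xi)$ conditioned on the first $j$ groups. As a function of the $j$-th group, $\nu_j$ is the norm of a Hilbert space valued polynomial. By Lemma~\ref{lem:ball}, there is $c>0$ such that the conditional expectation of $(\nu_{j-1}/\nu_j)^c$, given the first $j-1$ groups, is at most $C$. Hence $\E(\ltwo p/|p|)^c\le C^{|J|}$. Markov's inequality, applied to both tails, gives $\big|\log|p(\xi)|-\log\ltwo p\big|\le C\eps N$ with the stated probability. We conclude by applying Lemma~\ref{lem:norms}, with $n=|J|$, to every minor.
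\end{proof}

We shall bound the Fock norm from below by evaluating the determinant at designed random values. A \emph{move of size $n$ and strength $K\ge1$} is the following operation. We take a set $J'$ of $n$ vertices and a set of not yet assigned edges, each having exactly one end in $J'$. We draw independent standard real Gaussian vectors $g_j$, $j\in J'$, of any dimension. To the chosen edges at $j$ we assign the values $(y_e)_{e\ni j}=\Gamma_jg_j$, where $\Gamma_j$ is a complex matrix with $\norm{\Gamma_j}\le K$. In a sequence of moves the sets of vertices and edges are fixed in advance, while the $\Gamma_j$ may depend on the outcomes of earlier moves.

\begin{lemma}[Cost of moves]\label{lem:moves}
Let $y$ be produced by $M$ moves of size $n$ and strength $K$ with vertex sets in $J$. Let $y_e=0$ on all other edges meeting $J$. For any values of the frozen variables,
\[
\ltwo{p_{0,J}(y)}\le(CKN/n)^{2LMn}\fock{p_{0,J}} .
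\]
\end{lemma}

\begin{proof}
Condition on all moves but the last one, and let $p$ be the determinant as a polynomial in the variables of that move. Let $\Gamma=\bigoplus_j\Gamma_j$. Both $p$ and $p\circ\Gamma$ have degree at most $2Ln$, and $p\circ\Gamma$ is a determinant of degree at most $2L$ in each $g_j$. On homogeneous polynomials, the Fock norm is a multiple of the Euclidean norm of the symmetric coefficient tensor. Thus $\fock{p\circ\Gamma}\le K^{2Ln}\fock p$. Lemma~\ref{lem:norms} for Gaussian variables now gives $\ltwo{p(\Gamma g)}\le(CKN/n)^{2Ln}\fock p$.

At the cost of this factor, we have replaced the values of the last move by standard complex Gaussians independent of everything else. We condition on these and repeat the argument for the preceding moves.
\end{proof}

\section{Triangularization of the coefficients}\label{sec:tri}

This section is deterministic. Let coefficients $\alpha_{ij}^\mu$, bounded by $\kappa$, be given for infinitely many $N$, and fix a free ultrafilter on these $N$. Until the end of Section~\ref{sec:identity}, limits in $N$ and the phrase ``for large $N$'' refer to this ultrafilter.

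Let $\Omega$ be the ultraproduct of the sets $[N]$ with its Loeb measure; see e.g.\ \cite{ES}. It is a nonatomic probability space. Every measurable map from $\Omega$ to a separable metric space is almost everywhere the limit of maps from $[N]$ to that space, called a \emph{lifting}. We use the same symbol for both. For uniformly bounded liftings, integrals are limits of averages.

Put $\cH=L^2(\Omega;\C^L)$. A closed subspace of $\cH$ is invariant under multiplication by $L^\infty(\Omega)$ if and only if it has the form $q\cH$, for a measurable field $q$ of orthogonal projections on $\C^L$.

A kernel acts on $\C^L$-valued functions on $[N]$, with the uniform probability measure, by $(\kk h)_i=\frac1N\sum_j\kk_{ij}h_j$. Norms and singular values of kernels refer to this action. A sequence of kernels with uniformly bounded entries defines a Hilbert--Schmidt \emph{limit operator} on $\cH$. For any $\theta>0$, such kernels have $O(\theta^{-2})$ singular values above $\theta$, and the corresponding singular vectors have entries $O(\theta^{-1})$. Truncating the singular value decomposition therefore shows that passing to the limit respects products, and that the $j$-th singular value converges for each $j$.

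A \emph{multiplier} is a uniformly bounded sequence of arrays $c=(c_{ij})$, with $c_{ij}\in\C^\ell$ indexed by ordered pairs. It defines two kernels
\[
\kk^c_{ij}=\alpha_{ij}(c_{ij}),\qquad\kc^c_{ij}=\alpha_{ji}(c_{ij})^\tp ,
\]
with limit operators $\pi(c)$ and $\check\pi(c)$. The second kernel is needed because a value assigned to an edge affects two entries of $W$. We have $\check\pi(c)=\pi(c')^\tp$ with $c'_{ij}=c_{ji}$. For a \emph{word} $\ww=(c_0,\dots,c_r)$ of length $r+1$ we set $\pi(\ww)=\pi(c_0)\cdots\pi(c_r)$, and likewise for $\check\pi$. Both maps are extended additively to finite sums of words.

\begin{definition}[Splitting, adapted matrix]
A \emph{splitting} consists of orthogonal projections $q_i^1,\dots,q_i^m$ on $\C^L$ with sum $1$, for all $N$ and $i\in[N]$, with $m$ independent of $N$. Each $s\in[m]$ is labeled \emph{small}, \emph{generic} or \emph{symmetric}. For symmetric $s$ we are also given matrices $\Theta_i^s=\bar q_i^s\Theta_i^sq_i^s$ that map the range of $q_i^s$ bijectively to that of $\bar q_i^s$. They satisfy $(\Theta_i^s)^\tp=\pm\Theta_i^s$, with a sign depending only on $s$.

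For a square matrix $B$ indexed by a set of vertices, let $B^s=q^sBq^s$, acting on the range of $q^s$. We call $B$ \emph{adapted} if
\[
q^sBq^{s'}=0\quad\text{for }s>s',\qquad\text{and}\qquad\Theta^sB^s=(B^s)^\tp\Theta^s\quad\text{for symmetric }s.
\]
\end{definition}

Sums and principal submatrices of adapted matrices are adapted. So are Schur complements with respect to a set of vertices, and this operation commutes with $B\mapsto B^s$.

\begin{proposition}[Triangularization]\label{prop:tri}
For every $\eps_0>0$ there are a splitting, a constant $K_1\ge1$ and coefficients $\wt\alpha_{ij}^\mu$ with $|\wt\alpha_{ij}^\mu|\le\sqrt{2L}\,\kappa$ such that the following hold for large $N$.
\begin{enumerate}[(i)]
\item The matrix $\wt W(y)$ defined by $\wt\alpha$ is adapted for all $y$, and $N^{-2}\sum_{i,j,\mu}|\alpha_{ij}^\mu-\wt\alpha_{ij}^\mu|^2\to0$.
\item For small $s$, we have $q_i^s\ne0$ for at most $\eps_0N$ vertices. Outside a set of $\eps_0N/2$ vertices, $|(\Theta_i^s)^{\pm1}|\le K_1$ for all symmetric $s$.
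\item Let $s$ be generic or symmetric, $q=q^s$ and $\theta>0$, and let $x$ be an operator of rank at most one on $q\cH$. There is a finite sum $f$ of words of length at least three with $\norm{q\pi(f)q-x}_1<\theta$. For generic $s$ one can also achieve $\norm{\bar q\check\pi(f)\bar q}_1<\theta$.
\end{enumerate}
\end{proposition}

We use Lomonosov's theorem in the following form \cite[Section 7.4]{RR}. A nonzero algebra of compact operators on a Hilbert space that has no nontrivial closed invariant subspace is norm dense in the compact operators.

\begin{proof}
We shall use the following observation about uniformly bounded arrays $\beta_{ij}^\mu\in\C^{L\times L}$:
\begin{equation}\label{eq:star}
\text{if the kernel }\beta_{ij}(c_{ij})\text{ has limit operator }0\text{ for every }c,\text{ then }N^{-2}\sum_{i,j,\mu}|\beta_{ij}^\mu|^2\to0 .
\end{equation}
To see this, choose $c_{ij}^\mu=\overline{(\beta_{ij}^\mu)_{ab}}$ and test on constant functions.

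\emph{Step 1: The chain.} Call a field of projections $p$ invariant if $p\cH$ is invariant under all $\pi(c)$. Take a maximal chain of invariant fields. It is closed under monotone limits, so the values $\int\Tr p$ form a closed subset of $[0,L]$. Hence there is a finite subchain $0=p_0<\dots<p_m=1$ such that for each $q^s=p_s-p_{s-1}$, either $\int\Tr q^s\le\eps_0/2$, or no invariant field lies strictly between $p_{s-1}$ and $p_s$. In the first case we label $s$ small.

Now fix $q=q^s$ that is not small. By triangularity, the compressions $\pi_q=q\pi q$ and $\check\pi_q=\bar q\check\pi\bar q$ are multiplicative on words. Let $\mathcal A$ be the nonunital algebra generated by the $\pi_q(c)$. No field strictly between $0$ and $q$ is invariant under $\mathcal A$. In particular $\mathcal A\ne0$, since $\Omega$ is nonatomic.

The algebra $\mathcal A$ is stable under left and right multiplication by $L^\infty(\Omega)$, because such factors can be absorbed in a multiplier. Its common kernel is therefore given by an invariant field, and must vanish. If $V\ne0$ is a closed invariant subspace of $q\cH$, then $\overline{\mathcal AV}\subset V$ is given by a nonzero invariant field, so $V=q\cH$. By Lomonosov's theorem, $\mathcal A$ is dense in the algebra $\mathcal K$ of compact operators on $q\cH$. By transposition, the $\check\pi_q(c)$ generate a dense subalgebra of the compact operators $\check{\mathcal K}$ on $\bar q\cH$.

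\emph{Step 2: A dichotomy.} Let $\cB\subset\mathcal K\oplus\check{\mathcal K}$ be the closed algebra generated by the pairs $(\pi_q(c),\check\pi_q(c))$. Suppose that $\cB$ has a nonzero element with one vanishing component. By Step 1 and the simplicity of the algebra of compact operators, $\cB$ contains one of the two summands, and then also the other. In this case we label $s$ generic.

Otherwise we label $s$ symmetric. Then each component of an element of $\cB$ determines the other. Choose an element of $\cB$ whose first component is close to an orthogonal projection of rank one. That component has an algebraically simple eigenvalue near $1$. The Riesz projection $(e,\check e)$ of the pair at this eigenvalue lies in $\cB$. Here $e=uv^*$ has rank one, and so $\check e\ne0$. Pick $\check u\ne0$ in the range of $\check e$, and let $\mathcal G$ be the closure of $\cB(u,\check u)$ in $q\cH\oplus\bar q\cH$.

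For $(b,\check b)\in\cB$ we have $ebe=\langle v,bu\rangle e$, and hence $\check e\check b\check e=\langle v,bu\rangle\check e$. It follows that
\[
\check e\,\check b\,\check h=\langle v,bh\rangle\,\check u\qquad\text{for all }(h,\check h)\in\mathcal G,\ (b,\check b)\in\cB .
\]
By the density from Step 1, $h=0$ if and only if $\check h=0$, and both coordinate projections of $\mathcal G$ are dense. Moreover, $\mathcal G$ is invariant under $L^\infty(\Omega)$, so it is given by a measurable field of subspaces of $\C^{2L}$. Almost every one of these subspaces is then the graph of a bijection $\Theta(\omega)$ from the range of $q(\omega)$ to that of $\bar q(\omega)$.

The invariance of $\mathcal G$ means that $\Theta\pi_q(c)h=\check\pi_q(c)\Theta h$ whenever $\Theta$ is bounded on the support of $h\in q\cH$. By \eqref{eq:star}, for every $K$,
\begin{equation}\label{eq:intertwine}
\frac1{N^2}\sum_{i,j\colon|\Theta_i|,|\Theta_j|\le K}\ \sum_\mu\big|\Theta_iq_i\alpha_{ij}^\mu q_j-(q_j\alpha_{ji}^\mu q_i)^\tp\Theta_j\big|^2\to0 .
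\end{equation}
Transposing and exchanging $i$ and $j$ shows that $\Theta^\tp$ satisfies \eqref{eq:intertwine} too. So do $\Theta\pm\Theta^\tp$, whose kernels are therefore invariant fields. At least one of these two is nonzero, hence almost everywhere bijective, and we replace $\Theta$ by it.

We lift the whole tuple $(q^s,\Theta^s)_s$ as a map into the space of tuples satisfying the conditions of a splitting. This gives a splitting with property (ii).

\emph{Step 3: Proof of (i).} For $i\ne j$, being adapted is a linear condition on the pair of entries $(B_{ij},B_{ji})$. Let $(\wt\alpha_{ij}^\mu,\wt\alpha_{ji}^\mu)$ be the orthogonal projection of $(\alpha_{ij}^\mu,\alpha_{ji}^\mu)$ onto this subspace, in the Hilbert--Schmidt norm. Let $\wt\alpha_{ii}^\mu=0$.

The blocks $q_i^s\alpha_{ij}^\mu q_j^{s'}$ with $s>s'$ tend to zero in mean square by \eqref{eq:star}. Any pair can be made adapted by deleting these blocks and redefining $q_j^s\alpha_{ji}^\mu q_i^s$ for symmetric $s$. If all $(\Theta^s)^{\pm1}$ are bounded by $K$ at $i$ and $j$, the second change is at most $K$ times the error in \eqref{eq:intertwine}. The limiting fraction of the other pairs tends to zero as $K\to\infty$. This proves (i).

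\emph{Step 4: Proof of (iii).} Let $f_1,f_2,f_3$ be sums of words. Their images are Hilbert--Schmidt, so the images of $f_1f_2f_3$ depend continuously, in trace norm, on those of $f_2$ in operator norm. We can make $\pi_q(f_2)$ approach any $uv^*$. In the generic case we can make $\check\pi_q(f_2)$ approach $0$ at the same time. For $u,v\neq0$, the vectors $\pi_q(f_1)u$ and $\pi_q(f_3)^*v$ range over dense subsets of $q\cH$. This gives (iii).
\end{proof}

\section{Perturbations generated by few vertices}\label{sec:layers}

Let $\ww=(c_0,\dots,c_r)$ be a word with $r\ge2$. Let $J_1,\dots,J_r$ be disjoint sets of $n$ vertices each, called \emph{layers}. We define
\begin{equation}\label{eq:layered}
\kk^\ww_{ij}=\frac1{n^r}\sum_{j_1\in J_1,\dots,j_r\in J_r}\kk^{c_0}_{ij_1}\kk^{c_1}_{j_1j_2}\cdots\kk^{c_r}_{j_rj},
\end{equation}
and $\kc^\ww$ in the same way. The next lemma produces these kernels as Schur complements.

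\begin{lemma}[Realization of a word]\label{lem:word}
For each $\theta>0$ there are $\vartheta,C'>0$, depending only on $\theta$, $r$, the bounds on the multipliers and the model parameters, such that the following holds for large $N$ and $n\ge\sqrt N$. Let $I_0$ be disjoint from $J'=J_1\cup\dots\cup J_r$. Let $Z\in\C^{I_0\times I_0}$ have norm at most $1$ and rank at most $k=\lfloor\vartheta n\rfloor$.

Then there are $r$ moves of size $n$ and strength $C'\sqrt{N/n}$ that assign values $y$ to the edges between consecutive sets in $I_0,J_1,\dots,J_r,I_0$. With $y_e=0$ on all other edges, they satisfy the following with probability at least $1/2$.
\begin{enumerate}[(i)]
\item $\norm{W(y)}+\norm{(1+W(y)_{J'J'})^{-1}}\le C'$.
\item The matrix $Y=-W(y)_{I_0J'}(1+W(y)_{J'J'})^{-1}W(y)_{J'I_0}$ obeys
\[
\norm Y\le C'\norm Z,\qquad\norm{Y-\kk^\ww\circ Z-(\kc^\ww\circ Z)^\tp}\le\theta\norm Z .
\]
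\item Suppose a second array of coefficients is given, whose entries in positions $(i,j)$ and $(j,i)$ are bounded by $\iota$ whenever some $(c_t)_{ij}\ne0$. Then its matrix \eqref{eq:W} at $y$ has norm at most $C'\iota$.
\end{enumerate}
\end{lemma}

We use the following consequence of \cite[Theorem 1.2]{BBvH}. Let $F$ be a centered Gaussian matrix of dimensions $O(N)$, and let $v^2$ be the norm of the covariance matrix of its entries. Then
\begin{equation}\label{eq:BBvH}
\E\norm F\le C\big(\norm{\E FF^*}^{1/2}+\norm{\E F^*F}^{1/2}+v(\log N)^{3/2}\big).
\end{equation}

\begin{proof}
\emph{Step 1: One layer.} We take $\vartheta\le1$. Let $G$ be an $n\times k$ matrix, with rows indexed by a layer, whose entries are independent centered complex Gaussians of variance $1/n$. Let $G',G''$ be deterministic matrices with $k$ columns and norms at most $3$. For kernels $\beta,\beta'$ with entries of norm at most $1$, put
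\[
F=\beta\circ(G'G^*),\qquad F'=\beta'\circ(GG''^*).
\]
The block column $j$ of $F$ is $\sum_a\bar G_{ja}T_{ja}$, where $T_{ja}=(G'_{ia}\beta_{ij})_i$. We have $\norm{T_{ja}}\le3$ and $\sum_aT_{ja}T_{ja}^*\le9$. Therefore, for every deterministic $Q\ge0$,
\begin{equation}\label{eq:var}
\E FQF^*\le9\max_j|Q_{jj}|,\qquad\E F^*F\le9k/n,\qquad v^2\le C/n .
\end{equation}
So $\E\norm F\le C$ by \eqref{eq:BBvH}, and $\norm F\le C$ with probability $1-o(1)$ by Gaussian concentration. The same holds for $F'$. We claim that
\begin{equation}\label{eq:product}
\E FF'=\beta''\circ(G'G''^*)\quad\text{with}\quad\beta''_{ii'}=\frac1n\sum_j\beta_{ij}\beta'_{ji'},\qquad\E\norm{FF'-\E FF'}\le C\sqrt\vartheta .
\end{equation}
The first identity is immediate. For the estimate, let $\hat G$ be an independent copy of $G$. The matrices $G_\pm=(G\pm\hat G)/\sqrt2$ are again independent copies, and
\[
F(G)F'(G)-F(\hat G)F'(\hat G)=F(G_+)F'(G_-)+F(G_-)F'(G_+).
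\]
By Jensen's inequality it suffices to bound $\E\norm{F(G)F'(\hat G)}$. Condition on $\hat G$ and use \eqref{eq:BBvH} and \eqref{eq:var} with $Q=F'(\hat G)F'(\hat G)^*$. Here $|Q_{jj}|\le9\sum_a|\hat G_{ja}|^2$, and the expected maximum of this over $j$ is at most $Ck/n$. This proves \eqref{eq:product}.

If $G$ is replaced by $\bar G$ in one of the two factors, the same estimate holds, and the mean of the product is zero.

\emph{Step 2: The moves.} Put $J_0=J_{r+1}=I_0$. Write $(-1)^rZ=G_0G_{r+1}^*$, where the factors have $k$ columns and norm $\norm Z^{1/2}$. Let $G_1,\dots,G_r$ be independent Gaussian matrices on the layers, as in Step 1. Assign
\[
y_{ij}=\sqrt N\,(G_tG_{t+1}^*)_{ij}\,(c_t)_{ij},\qquad i\in J_t,\ j\in J_{t+1},\ 0\le t\le r .
\]
Move $t$ draws $G_t$ and assigns the edges between $J_{t-1}$ and $J_t$. Move $r$ also assigns those between $J_r$ and $I_0$. If some $\norm{G_t}>3$, which has probability $o(1)$, all later moves assign zero. These moves have the stated strength. Since $Y$ is homogeneous in the scale of $Z$, we may assume $\norm Z=1$.

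The block of $W(y)$ in position $(J_t,J_{t+1})$ is $F_t=\kk^{c_t}\circ(G_tG_{t+1}^*)$. The block in position $(J_{t+1},J_t)$ is $\check F_t^\tp$, where $\check F_t=\kc^{c_t}\circ(G_tG_{t+1}^*)$. Step 1 gives the bound on $\norm{W(y)}$, as well as (iii). By Step 1 and Markov's inequality, the following also hold with probability at least $3/4$:
\begin{gather*}
\norm{F_{t-1}\check F_{t-1}^\tp}+\norm{\check F_t^\tp F_t}\le C'\sqrt\vartheta\qquad(1\le t\le r),\\
\norm{F_0\cdots F_r-(-1)^r\kk^\ww\circ Z}+\norm{\check F_0\cdots\check F_r-(-1)^r\kc^\ww\circ Z}\le C'\sqrt\vartheta .
\end{gather*}
For the second line we applied \eqref{eq:product} successively to $G_1,\dots,G_r$. The constant $C'$ does not depend on $\vartheta$.

We compute $Y$ by eliminating $J_1,\dots,J_r$ in this order. By the first line, each pivot block is $1+O(\sqrt\vartheta)$, and each term in which a path reverses its direction is $O(\sqrt\vartheta)$. Thus (i) holds for small $\vartheta$, and
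\[
Y=(-1)^r\big(F_0\cdots F_r+(\check F_0\cdots\check F_r)^\tp\big)+O(\sqrt\vartheta).
\]
The second line now gives (ii).
\end{proof}

To combine Lemma~\ref{lem:word} with Proposition~\ref{prop:tri}~(iii), we convert trace norm bounds into bounds on entrywise products.

\begin{lemma}\label{lem:schur}
Let $\kk$ be a kernel with $\norm\kk_1\le\theta^2$. There is a set of at most $2\theta N$ vertices such that $\norm{\kk\circ Z}\le\theta\norm Z$ for every $Z$ indexed by the remaining vertices.
\end{lemma}

\begin{proof}
The singular value decomposition gives $\kk_{ij}=\sum_tu_t(i)v_t(j)^*$, where $\sum_t|u_t(i)|^2$ and $\sum_t|v_t(i)|^2$ both have average $\norm\kk_1$ over $i$. Discard the vertices at which one of these sums exceeds $\theta$. Regarding $u_t$ and $v_t$ as block diagonal matrices, we have $\kk\circ Z=\sum_tu_tZv_t^*$. Its norm is at most $\norm{\sum u_tu_t^*}^{1/2}\norm Z\norm{\sum v_tv_t^*}^{1/2}\le\theta\norm Z$.
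\end{proof}

\section{Kronecker matrices with identity expectation}\label{sec:identity}

The next proposition is the central step in the proof of Theorem~\ref{thm:small}.

\begin{proposition}\label{prop:identity}
For all $\gamma,D>0$ there are $\eta>0$ and $N_0$, depending only on $\gamma,D$ and the model parameters, such that $\P(\fd_\eta(1+W)>\gamma N)\le N^{-D}$ for $N\ge N_0$.
\end{proposition}

\subsection{Standard estimates}\label{sec:standard}

\emph{Norms.} For every deterministic $I\subset[N]$, we have w.o.p.
\begin{equation}\label{eq:norm}
\norm{W_{II}}\le C\max_{i\in I}\Big(\frac1N\sum_{j\in I}\sum_\mu\big(|\alpha_{ij}^\mu|^2+|\alpha_{ji}^\mu|^2\big)\Big)^{1/2}+N^{-1/4}.
\end{equation}
This follows from \cite[Corollary 3.12]{BvH} by truncation and symmetrization, applied to the upper and lower triangular parts of the $L^2$ blocks.

\emph{Moments.} In Wigner's expansion of the expected normalized trace of a monomial in $W,W^*,A,A^*$, only walks that traverse each edge of a tree twice contribute. If $W$ and $W^*$ occur $2r$ times in total, this expectation equals
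\begin{equation}\label{eq:trees}
\frac1{N^{r+1}}\sum_{i_0,\dots,i_r}\phi(i_0,\dots,i_r)+o(1),
\end{equation}
where $\phi$ is a bounded function determined by the coefficients. If they occur an odd number of times, it is $o(1)$. The free Wick formula gives the same expressions for $\fX$.

Changing the variables at one vertex changes $X$ by a matrix of rank at most $2L$. By Azuma's inequality, the distribution function of the singular values of $X-\zeta$ is w.o.p.\ within $N^{-1/4}$ of its mean; see \cite{BC}. Consequently, for fixed $\eta,\gamma>0$ and bounded $\zeta$,
\begin{equation}\label{eq:hermglobal}
\Big|\frac1{LN}\cL_\eta(X-\zeta)-U_\eta(\zeta)\Big|\le\gamma\qquad\text{w.o.p.}
\end{equation}
This is the Hermitian global law for \eqref{eq:herm}; compare \cite[Theorem 2.7]{AEKN}.

\emph{Determinants.} For a norm bounded sequence $B$ of square matrices of size at most $LN$, put
\[
\cL(B)=\inf_{\eta>0}\lim_N\frac1N\cL_\eta(B).
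\]
Up to normalization, this is the logarithm of the Fuglede--Kadison determinant in the tracial ultraproduct. It is additive over products and over the diagonal blocks of block triangular matrices \cite{Brown,HS}. If the inverses are bounded, it equals $\lim\frac1N\log|\det B|$.

If $Y$ has rank $r$, then
\begin{equation}\label{eq:lowrank}
|\cL_\eta(B+Y)-\cL_\eta(B)|\le2r\log(1+\norm Y/\eta).
\end{equation}
Indeed, the two positive matrices in the definition of $\cL_\eta$ are comparable up to the factor $(1+\norm Y/\eta)^2$, and their difference has rank at most $2r$.

Finally, for $A=1$ and $J=[N]$ we have $\fock{p_{0,J}}\ge|p_{0,J}(0)|=1$. Proposition~\ref{prop:typical} gives the a priori bound
\begin{equation}\label{eq:apriori}
|\det(1+W)|\ge\mathrm e^{-CN}\qquad\text{w.o.p.}
\end{equation}

\subsection{Proof of Proposition~\ref{prop:identity}}

Suppose that the proposition fails. Then there are $\gamma,D>0$, numbers $\eta_N\to0$ and, for infinitely many $N$, matrices $X=1+W$ with common model parameters such that
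\begin{equation}\label{eq:bad}
\P\big(\fd_{\eta_N}(X)>\gamma N\big)>N^{-D}.
\end{equation}
Fix an ultrafilter as in Section~\ref{sec:tri}. The expected $*$-moments of $W$ converge to those of a bounded operator $w$ in a tracial von Neumann algebra. Let $u(t)$ be $L$ times the logarithm of the Fuglede--Kadison determinant of $1+tw$. The function $u$ is subharmonic on $\C$ \cite{Brown}, and $u(1)$ is finite by \eqref{eq:hermglobal} and \eqref{eq:apriori}. A segment is not thin at its endpoint \cite[Theorem 3.8.3]{Ransford}, so
\begin{equation}\label{eq:thin}
\limsup_{t\uparrow1}u(t)=u(1).
\end{equation}
We shall prove that, for all small $\eps>0$,
\begin{equation}\label{eq:goal}
u(1)-\gamma\ge(1-\eps)\,u(\sqrt{1-\eps})-C'\eps|\log\eps| .
\end{equation}
Here and below, $C'$ may depend on the objects chosen in Step 1, but not on $\eps$ or $N$. Since \eqref{eq:goal} contradicts \eqref{eq:thin}, this will finish the proof.

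\medskip\noindent\emph{Step 1: Choice of the words.}
Choose $\eps_0\in(0,1)$ such that the right-hand side of \eqref{eq:norm} is at most $1/4$ for large $N$, whenever $|I|\le\eps_0N$ and the coefficients are bounded by $\sqrt{2L}\,\kappa$. Apply Proposition~\ref{prop:tri}, and put $\wt X=1+\wt W(\xi)$ and
\[
\theta=\frac{\eps_0}{8mL^2K_1^4}.
\]
For each $s$ that is not small and all $a,b\in[L]$, choose a sum of words $f^{sab}$ as in Proposition~\ref{prop:tri}~(iii), with accuracy $\theta^2$, for the limit operator of the kernel $q_i^sE_{ab}q_j^s$.

Each word occurring in these sums will get its own layers. Let $M$ be the total number of layers. (If all $s$ are small, we take $M=1$ and leave that layer unused.) Let $\vartheta$ be small enough for Lemma~\ref{lem:word} to apply to all these words with accuracy $\theta/M$.

Put $\Delta_{ij}=\sum_\mu(|\alpha_{ij}^\mu-\wt\alpha_{ij}^\mu|^2+|\alpha_{ji}^\mu-\wt\alpha_{ji}^\mu|^2)$. Choose $\iota=\iota_N\to0$, $\iota>0$, with $N^{-2}\sum\Delta_{ij}\le\iota^4$. We set all chosen multipliers to zero at the pairs with $\Delta_{ij}>\iota^2$. From now on the kernels $\kk^c$ and $\kc^c$ are formed with $\wt\alpha$. Neither change affects the limit operators.

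\medskip\noindent\emph{Step 2: Choice of the vertex sets.}
Fix a small $\eps>0$, and let $n=\lfloor\eps N/M\rfloor$ and $k=\lfloor\vartheta n\rfloor$. Choose $M$ disjoint layers of size $n$ uniformly at random. Let $J$ consist of the layers and of the at most $\iota^2N$ vertices $i$ with $\frac1N\sum_j\Delta_{ij}>\iota^2$. Put $I=[N]\setminus J$.

By the law of large numbers and a diagonal argument, we can fix the layers so that two properties hold. First, the kernels \eqref{eq:layered} of all chosen words have the limit operators $\pi(\ww)$ and $\check\pi(\ww)$. Second, each average in \eqref{eq:trees} has the same limit when it is taken over $I^{r+1}$. The second property means that the expected $*$-moments of $W_{II}$ converge to those of $\sqrt{1-\eps}\,w$.

Let $\kk^{sab}$ and $\kc^{sab}$ be the sums of the kernels \eqref{eq:layered} over the words of $f^{sab}$. Each summand is a product of at least three operators with bounded Hilbert--Schmidt norms. The $j$-th singular values are therefore $O(j^{-3/2})$, uniformly in $N$, and trace norms pass to the limit. Thus for large $N$ the kernels
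\begin{equation}\label{eq:errors}
q_i^s\big(\kk^{sab}_{ij}-E_{ab}\big)q_j^s\qquad\text{and, for generic }s,\qquad\bar q_i^s\,\kc^{sab}_{ij}\,\bar q_j^s
\end{equation}
have trace norm at most $\theta^2$.

Let $T\subset I$ consist of the vertices of $I$ that Lemma~\ref{lem:schur} discards for one of these kernels, and of those at which some $|(\Theta_i^s)^{\pm1}|>K_1$. Then $|T|\le\eps_0N$. Put $I_0=I\setminus T$.

\medskip\noindent\emph{Step 3: Choice of a realization.}
The following statements hold w.o.p.
\begin{enumerate}[(a)]
\item $\norm X+\norm{\wt X}\le C$ and $\norm{X_{II}-\wt X_{II}}=o(1)$. Moreover $\norm{\wt W_{TT}}\le1/4$, and $\norm{\wt W^s}\le1/4$ for small $s$.
\item $|\det\wt X_{II}|\ge\mathrm e^{-CN}$.
\item The singular value distributions of $X$ and $X_{II}$ are within $o(1)$ of their means.
\item $\log|\det X|\ge\log\fock{p_{0,J}}-C\eps|\log\eps|N$.
\end{enumerate}
These follow, in this order, from \eqref{eq:norm}, from \eqref{eq:apriori}, from the concentration recalled in Section~\ref{sec:standard} and from Proposition~\ref{prop:typical}. For large $N$ we can therefore fix a realization of $\xi$ that satisfies (a)--(d) and lies in the event in \eqref{eq:bad}. For these realizations,
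\begin{equation}\label{eq:limits}
\lim_N\frac1N\log|\det X|\le\cL(X)-\gamma=u(1)-\gamma,\qquad\cL(\wt X_{II})=(1-\eps)\,u(\sqrt{1-\eps}).
\end{equation}

Let $S=\wt X_{I_0I_0}-\wt X_{I_0T}\wt X_{TT}^{-1}\wt X_{TI_0}$. This matrix is adapted, $\norm S\le C$, and
\begin{equation}\label{eq:factor}
\cL(\wt X_{II})=\lim_N\frac1N\log|\det\wt X_{TT}|+\sum_s\cL(S^s).
\end{equation}
For small $s$, the inverse of $S^s$ is a submatrix of the inverse of $\wt X_{II}^s$. Hence all singular values of $S^s$ are at least $3/4$. For every $s$, (a) and (b) give $|\det S^s|\ge\mathrm e^{-CN}$. So $S^s$ has at most $CN/|\log\tau|$ singular values below $\tau<1$. We fix $\tau_0\in(0,1/4)$, depending on $\eps$ but not on $N$, such that each $S^s$ has at most $k$ singular values below $\tau_0$.

\medskip\noindent\emph{Step 4: Realization of a low-rank matrix.}
Let $s$ be generic or symmetric. Let $R=q^sRq^s$ be indexed by $I_0$, with rank at most $k$ and $\norm R\le1$. For symmetric $s$, assume also $\Theta^sR=R^\tp\Theta^s$. We claim that moves on the layers belonging to $s$ produce, with probability at least $2^{-M}$, an adapted contribution $Y$ to the Schur complement on $I_0$ such that
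\begin{equation}\label{eq:realize}
\norm Y\le K_2\norm R,\qquad\norm{Y^s-R}\le\frac{\norm R}{2K_1^2}.
\end{equation}
Here $K_2\ge1$ does not depend on $\eps$.

Write $R=\sum_{a,b}E_{ab}\otimes R^{ab}$. Each $R^{ab}$ has rank at most $k$ and norm at most $\norm R$. We apply Lemma~\ref{lem:word}, for the coefficients $\wt\alpha$ and the second array $\alpha-\wt\alpha$, to every word of $f^{sab}$ with $Z=R^{ab}$. Layers of different words are not connected, so the contributions add up. Each of them is a Schur complement of an adapted matrix. Their sum $Y$ is therefore adapted, and
\[
\norm{Y^s-R_1-R_2^\tp}\le\theta\norm R,\qquad R_1=\sum_{a,b}q^s(\kk^{sab}\circ R^{ab})q^s,\quad R_2=\sum_{a,b}\bar q^s(\kc^{sab}\circ R^{ab})\bar q^s .
\]
By \eqref{eq:errors} and Lemma~\ref{lem:schur}, $\norm{R_1-R}\le L^2\theta\norm R$. For generic $s$ we also have $\norm{R_2}\le L^2\theta\norm R$, and \eqref{eq:realize} follows.

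For symmetric $s$, adaptedness gives $\Theta_i^sq_i^s\kk^c_{ij}q_j^s=\bar q_i^s\kc^c_{ij}\bar q_j^s\Theta_j^s$ for every multiplier, and hence the same identity for every word. So $R_2=\Theta^sR_1(\Theta^s)^{-1}$, that is, $R_2^\tp=(\Theta^s)^{-1}R_1^\tp\Theta^s$. The assumption on $R$ yields $\norm{R_2^\tp-R}\le K_1^2L^2\theta\norm R$, and thus $\norm{Y^s-2R}\le3K_1^2L^2\theta\norm R$. Running the construction with $R/2$ gives \eqref{eq:realize}.

\medskip\noindent\emph{Step 5: Removal of the small singular values.}
Put $\tau_s=(8K_1^2K_2)^{-s}\tau_0$. We treat the indices $s$ that are not small in increasing order. At stage $s$ we add a contribution $Y_s$ with $\norm{Y_s}\le K_1K_2\tau_s$. By the choice of the $\tau_s$,
\begin{equation}\label{eq:tail}
\sum_{s'>s}\norm{Y_{s'}}\le\frac{\tau_s}{4K_1},\qquad0\le s\le m .
\end{equation}
Let $B$ be the sum of $S$ and the contributions of the stages before $s$. It is adapted. By \eqref{eq:tail}, $B^s$ has at most $k$ singular values below $K_1\tau_s$.

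For generic $s$, we raise the singular values of $B^s$ that lie below $\tau_s$ to $\tau_s$, and call the change $R$. For symmetric $s$, the matrix $\Theta^sB^s$ is a symmetric or antisymmetric bilinear form on the range of $q^s$. In the antisymmetric case this space has even dimension, because $\Theta^s$ is nondegenerate. We raise the singular values below $\tau_s$ to $\tau_s$ in the normal form of $\Theta^sB^s$ under unitary congruence \cite[Section 4.4]{HJ}, and call the change $\Theta^sR$. This change has the same symmetry as $\Theta^s$, so $\Theta^sR=R^\tp\Theta^s$.

In both cases $R$ has rank at most $k$, $\norm R\le K_1\tau_s$, and all singular values of $B^s+R$ are at least $\tau_s/K_1$. Let $Y_s$ be the contribution from Step 4. By \eqref{eq:realize}, all singular values of $(B+Y_s)^s$ are at least $\tau_s/(2K_1)$.

If an application of Lemma~\ref{lem:word} fails, all later moves assign zero. With probability at least $2^{-M}$, none fails. On this event put $Y=\sum_sY_s$. Then $Y$ is adapted and $\norm Y\le\tau_0$. Its rank is at most $L\eps N$, since it factors through the layers. By \eqref{eq:tail}, all singular values of all blocks $(S+Y)^s$ are at least $\tau_*=\tau_m/(4K_1)$. The ratio $\tau_0/\tau_*$ does not depend on $\eps$. With $\eta=\eps\tau_*$, we obtain from \eqref{eq:lowrank} that
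\begin{equation}\label{eq:repaired}
\log|\det(S+Y)^s|\ge\cL_\eta\big((S+Y)^s\big)-L\eps^2N\ge\cL_\eta(S^s)-C'\eps|\log\eps|N .
\end{equation}

\medskip\noindent\emph{Step 6: Conclusion.}
Let $y$ equal $\xi$ on the edges within $I$, the values from Step 5 on the assigned edges, and zero elsewhere. Put $X(y)=1+W(y)$ and $\wt X(y)=1+\wt W(y)$. We work on the event of success.

The submatrices of $\wt X(y)$ on $T$ and on $J$ are not connected to each other, and their inverses are bounded by $C'$. Eliminating them leaves $S+Y$, which is block triangular with boundedly invertible diagonal blocks. Hence $\norm{\wt X(y)^{-1}}$ is bounded uniformly in $N$. On the other hand, $\norm{X(y)-\wt X(y)}=o(1)$ by (a) and Lemma~\ref{lem:word}~(iii). Using \eqref{eq:repaired}, we find
\[
\log|\det X(y)|=\log|\det\wt X(y)|+o(N)\ge\log|\det\wt X_{TT}|+\sum_s\cL_\eta(S^s)-C'\eps|\log\eps|N .
\]

Now $\det X(y)=p_{0,J}(y)$, and $y$ was produced by at most $M$ moves of size $n$ and strength $C'\sqrt{N/n}$. By Lemma~\ref{lem:moves}, the same lower bound holds for $\log\fock{p_{0,J}}$, with a larger $C'$. By (d) it holds for $\log|\det X|$. We divide by $N$, take the limit and use \eqref{eq:factor} and \eqref{eq:limits}. This gives \eqref{eq:goal} and proves Proposition~\ref{prop:identity}.\qed

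\section{Proofs of Theorems~\ref{thm:global} and \ref{thm:small} and of Corollary~\ref{cor:poly}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We absorb $\zeta$ into $A$ and let $C$ depend on $K$. Since $|a_i^{-1}|\le C/|\det a_i|$, we have $\sum_i|a_i^{-1}|^{1/L}\le CN$. For $b>0$ put $\lambda_i=\min\{1,b/|a_i^{-1}|\}$ and $J=\{i\colon\lambda_i<1\}$. Given $\eps\in(0,1/2)$, we can choose $b$, independent of $N$, such that
\[
|J|+\sum_i|\log\lambda_i|\le Cb^{-1/L}N\le\eps N .
\]
Let $X_1=1+A^{-1}W$ and $X_2=1+\lambda A^{-1}W\lambda$. We have $X^{-1}=X_1^{-1}A^{-1}$ and $A^{-1}(A^{-1})^*\le b^2\lambda^{-2}$. Also $\det(1+\lambda^{-1}Q\lambda^{-1})\le\det\lambda^{-2}\det(1+Q)$ for $Q\ge0$. Hence
\[
\fd_{\eta/b}(X)\le\fd_\eta(X_1)+L\eps N .
\]

The polynomial $p_{\eta,J}$ of $X_2$ arises from that of $X_1$ by the substitution $y_{ij}\mapsto\lambda_i\lambda_jy_{ij}$. A term of a minor contains at most $L$ entries from the rows of a vertex and at most $L$ from its columns. So the substitution multiplies each coefficient by a number between $\prod_i\lambda_i^{2L}$ and $1$. The two Fock norms therefore agree up to a factor $\mathrm e^{2L\eps N}$, also for $\eta=0$.

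Both determinants are almost surely nonzero. We apply Proposition~\ref{prop:typical}, which does not need bounded coefficients, to $X_1$ and $X_2$, with $\eta$ and with $0$. It gives
\[
\fd_\eta(X_1)\le\fd_\eta(X_2)+C\eps|\log\eps|N\qquad\text{w.o.p.}
\]
The coefficients of $X_2$ are bounded by $b\kappa$, so Proposition~\ref{prop:identity} applies to $X_2$. Choosing first $\eps$ and then $\eta$ small proves \eqref{eq:small}.

For the bound on $U_\eta-U_0$, replace every vertex by $r$ copies carrying the same coefficients. The new model has the same model parameters, the same set $\Lambda_K$ and, by \eqref{eq:dyson}, the same measure $\rho^\zeta$. Apply \eqref{eq:small} and \eqref{eq:hermglobal} to it and let $r\to\infty$. This gives $U_\eta(\zeta)-U_{\eta'}(\zeta)\le\gamma$ for all $\eta'>0$, and we let $\eta'\downarrow0$. Finally, \eqref{eq:logdet} follows from this bound, \eqref{eq:small} and \eqref{eq:hermglobal}.
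\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The support of $\sigma$ and, w.o.p., the spectrum of $X$ lie in a disc of radius $C$. By uniform approximation we may assume that $f$ is smooth and supported in a fixed disc $\mathbb B$. With $U_X(\zeta)=\frac1{LN}\log|\det(X-\zeta)|$, Girko's formula reads
\[
\frac1{LN}\sum_{\lambda\in\spec X}f(\lambda)-\int f\,\dd\sigma=\frac1{2\pi}\int_{\mathbb B}\Delta f\,(U_X-U_0)\,\dd^2\zeta .
\]
The function $|\det(a_i-\zeta)|^{-1/L}$ is at most the average of $|\lambda-\zeta|^{-1}$ over the eigenvalues $\lambda$ of $a_i$. Its integral over $\mathbb B$ is thus at most $C$, and $\mathbb B\setminus\Lambda_K$ has area at most $C/K$ for large $K$.

By \eqref{eq:logdet}, Fubini's theorem and Markov's inequality, the following holds with probability $1-O(N^{-D})$: we have $|U_X-U_0|\le2/K$ on $\mathbb B$ outside a set of area $C/K$. Logarithmic potentials of probability measures on a fixed disc are bounded in $L^2(\mathbb B)$. Hence $\int_{\mathbb B}|U_X-U_0|\,\dd^2\zeta\le CK^{-1/2}$ by the Cauchy--Schwarz inequality. Choosing $K$ large completes the proof.
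\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Write $P$ for $P(X_1,\dots,X_d)$. The usual linearization represents $P-\zeta$ as the Schur complement of the lower right block of
\[
\mathcal X^\zeta=\begin{pmatrix}Q_0-\zeta&Q_1\\Q_2&1+Q_3\end{pmatrix}.
\]
Here the blocks of the $Q_j$ are affine in $X_1,\dots,X_d$, and $Q_3$ is strictly block triangular. Thus $\mathcal X^\zeta$ is a Kronecker matrix with some fixed $L'\ge L$. The determinants of the diagonal blocks of its expectation are, up to sign, monic polynomials of degree $L$ in $\zeta$. As in the preceding proof, Theorem~\ref{thm:small} applies to $\mathcal X^\zeta$, at spectral parameter $0$, for all $\zeta$ in a given disc $\mathbb B$ outside a set of area $O(1/K)$.

Since $(P-\zeta)^{-1}$ is a submatrix of $(\mathcal X^\zeta)^{-1}$, we have $\fd_\eta(P-\zeta)\le\fd_\eta(\mathcal X^\zeta)$. The preceding argument and the Borel--Cantelli lemma give, almost surely,
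\[
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1N\int_{\mathbb B}\fd_\eta(P-\zeta)\,\dd^2\zeta=0 .
\]
For fixed $\eta>0$, the function $\frac1{LN}\cL_\eta(P-\zeta)$ converges almost surely to the trace of $\frac12\log(|x-\zeta|^2+\eta^2)$, locally uniformly in $\zeta$. This follows from the moment assumption, the norm bound and the concentration argument of Section~\ref{sec:standard}. As $\eta\downarrow0$, the limit decreases to the logarithmic potential of the Brown measure of $x$. So the potentials converge almost surely in $L^1(\mathbb B)$, and the measures converge weakly.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:ball}}\label{app}

Here the constants $c,C>0$ may also depend on $d$. We assume $\ltwo p=1$ and $t<1$.

Suppose first that $p$ is scalar and depends on a single vector $\xi_e$. By the moment bounds, one of its coefficients has modulus at least $c$. The set $\{|p|\le t\}$ then meets the ball of radius $\varrho\ge1$ in a set of volume at most $C\varrho^\ell t^{c}$ \cite{CW}. So $\P(|p|\le t)\le C\varrho^{-2}+C\varrho^\ell t^c$, and optimizing $\varrho$ proves the claim in this case. In particular, all norms $L^q$, $1\le q<\infty$, are comparable to the norm of the coefficients on such polynomials.

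In general we use induction on the \emph{order} $r\le d$ of $p$, which is the largest number of different vectors $\xi_e$ in a monomial. Order zero is trivial.

For each order, the scalar case implies the Hilbert space valued case. Indeed, let $g$ be an independent standard Gaussian vector in the Hilbert space. By the Paley--Zygmund inequality, the scalar polynomial $\langle g,p\rangle$ has $L^2$-norm at least $1/2$ with probability at least $1/6$ in $g$. Hence
\[
\tfrac16\,\P(|p|\le t)\le Ct^{c}+\P\big(|\langle g,p\rangle|>t^{-1/2}|p|\big)\le Ct^c+t .
\]

Now let $p$ be scalar of order $r\ge1$, and let $p=\sum_Sp_S$ be its Hoeffding decomposition. Each $p_S$ is a polynomial of degree at most $d$ in $(\xi_e)_{e\in S}$ that is centered in each of these vectors. Put $p_*=\sum_{|S|=r}p_S$. If $\ltwo{p_*}\le t^{1/2}$, then $\P(|p_*|>t^{1/4})\le t^{1/2}$, and the claim follows from the induction hypothesis for $p-p_*$. So we assume $\ltwo{p_*}>t^{1/2}$.

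Let $r=1$. If some $\ltwo{p_{\{e\}}}\ge t^{3/4}$, we condition on the other vectors and use the case of a single vector. Otherwise we apply the Berry--Esseen theorem to the real or the imaginary part of $p$, whichever has the larger variance. That variance is at least $t/2$, and we obtain $\P(|p|\le t)\le Ct^{1/4}$.

Let $r\ge2$. We use decoupling as in \cite{CTV}. By a random choice, the vectors can be split into two groups $\xi'$ and $\xi''$ such that the sets $S$ of size $r$ with exactly one element in the first group carry at least the fraction $2^{-r}$ of $\ltwo{p_*}^2$. Let $\hat\xi'$ be an independent copy of $\xi'$, and put $\wt p=p(\xi',\xi'')-p(\hat\xi',\xi'')$. By Jensen's inequality,
\[
\P(|p|\le t)^2\le\P(|\wt p|\le2t).
\]
As a polynomial in $\xi''$, $\wt p$ has order at most $r-1$. Its Hoeffding component of order $r-1$ in $\xi''$ is a polynomial of order one in $(\xi',\hat\xi')$, with values in $L^2(\xi'')$ and with norm at least $ct^{1/2}$. By the case $r=1$, the $L^2(\xi'')$-norm of $\wt p$ is at least $t^{3/4}$, except with probability $Ct^c$. The induction hypothesis in $\xi''$ now gives $\P(|\wt p|\le2t)\le Ct^c$.\qed

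\begin{thebibliography}{99}\small

\bibitem{AEK} O.~Ajanki, L.~Erd\H os, T.~Kr\"uger, \emph{Stability of the matrix Dyson equation and random matrices with correlations}, Probab. Theory Related Fields 173 (2019).

\bibitem{AEK18} J.~Alt, L.~Erd\H os, T.~Kr\"uger, \emph{Local inhomogeneous circular law}, Ann. Appl. Probab. 28 (2018).

\bibitem{AEKN} J.~Alt, L.~Erd\H os, T.~Kr\"uger, Yu.~Nemish, \emph{Location of the spectrum of Kronecker random matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019); arXiv:1706.08343.

\bibitem{AK21} J.~Alt, T.~Kr\"uger, \emph{Inhomogeneous circular law for correlated matrices}, J. Funct. Anal. 281 (2021).

\bibitem{AK24} J.~Alt, T.~Kr\"uger, \emph{Spectrum occupies pseudospectrum for random matrices with diagonal deformation and variance profile}, preprint (2024).

\bibitem{Bai} Z.~D.~Bai, \emph{Circular law}, Ann. Probab. 25 (1997).

\bibitem{BBvH} A.~Bandeira, M.~Boedihardjo, R.~van Handel, \emph{Matrix concentration inequalities and free probability}, Invent. Math. 234 (2023).

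\bibitem{BvH} A.~Bandeira, R.~van Handel, \emph{Sharp nonasymptotic bounds on the norm of random matrices with independent entries}, Ann. Probab. 44 (2016).

\bibitem{BC} C.~Bordenave, D.~Chafa\"\i, \emph{Around the circular law}, Probab. Surv. 9 (2012).

\bibitem{Brown} L.~G.~Brown, \emph{Lidskii's theorem in the type II case}, in: Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986.

\bibitem{CW} A.~Carbery, J.~Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. 8 (2001).

\bibitem{CKMYZ} B.~Collins, Y.~Kitagawa, A.~Miyagawa, W.~Yuan, P.~Zhong, \emph{Brown measures and spectral convergence for arbitrary GUE polynomials}, arXiv:2611.12785.

\bibitem{Cook} N.~Cook, \emph{Lower bounds for the smallest singular value of structured random matrices}, Ann. Probab. 46 (2018).

\bibitem{CGH} N.~Cook, A.~Guionnet, J.~Husson, \emph{Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022).

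\bibitem{CHNR} N.~Cook, W.~Hachem, J.~Najim, D.~Renfrew, \emph{Non-Hermitian random matrices with a variance profile (I): deterministic equivalents and limiting ESDs}, Electron. J. Probab. 23 (2018).

\bibitem{CTV} K.~Costello, T.~Tao, V.~Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. 135 (2006).

\bibitem{DH} K.~Dykema, U.~Haagerup, \emph{DT-operators and decomposability of Voiculescu's circular operator}, Amer. J. Math. 126 (2004).

\bibitem{ES} G.~Elek, B.~Szegedy, \emph{A measure-theoretic approach to the theory of dense hypergraphs}, Adv. Math. 231 (2012).

\bibitem{Girko} V.~L.~Girko, \emph{The circular law}, Teor. Veroyatnost. i Primenen. 29 (1984).

\bibitem{HS} U.~Haagerup, H.~Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. 100 (2007).

\bibitem{Han1} Y.~Han, \emph{Brown measure convergence for the spectrum of polynomials in Ginibre matrices}, arXiv:2606.01664.

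\bibitem{HanBand} Y.~Han, \emph{The circular law for non-Hermitian random band matrices: optimal bandwidth, periodic profile and discrete law}, arXiv:2609.01295.

\bibitem{Han2} Y.~Han, \emph{Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints}, arXiv:2611.20657.

\bibitem{HRS} J.~W.~Helton, R.~Rashidi Far, R.~Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math. Res. Not. (2007).

\bibitem{HJ} R.~Horn, C.~Johnson, \emph{Matrix analysis}, 2nd ed., Cambridge University Press, 2013.

\bibitem{NW} N.~Nisan, A.~Wigderson, \emph{Lower bounds on arithmetic circuits via partial derivatives}, Comput. Complexity 6 (1996/97).

\bibitem{RR} H.~Radjavi, P.~Rosenthal, \emph{Simultaneous triangularization}, Springer, 2000.

\bibitem{Ransford} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

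\bibitem{SSS} A.~Sah, J.~Sahasrabudhe, M.~Sawhney, \emph{The sparse circular law, revisited}, Bull. Lond. Math. Soc. 57 (2025).

\bibitem{Sniady} P.~\'Sniady, \emph{Random regularization of Brown spectral measure}, J. Funct. Anal. 193 (2002).

\bibitem{TV} T.~Tao, V.~Vu, \emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M.~Krishnapur, Ann. Probab. 38 (2010).

\end{thebibliography}

\end{document}
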